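\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}
\newcommand{\hi}{\operatorname{hi}}
\newcommand{\lo}{\operatorname{lo}}

\title{A $2.6^n$ Upper Bound\\ on the Maximum Number of Stable Matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1976 Knuth asked for $f(n)$, the largest number of stable matchings in an instance with $n$ men and $n$ women. Known constructions give roughly $2.28^n$ stable matchings, and the best upper bound so far is $2.999^n$, due to Kawarabayashi, Wada and Yoneda. We prove that $f(n)<2.6^n$ for every $n\ge1$. The proof is an induction on the rotation poset with a weighted measure of size. It rests on an inequality that limits how long two eventual partners can move independently of each other. We also show that a stable roommates instance with $n$ agents has at most $\sqrt{f(n)}<1.613^n$ stable matchings.
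\end{abstract}

\section{Introduction}

In the stable matching problem of Gale and Shapley~\cite{GS}, each of $n$ men and $n$ women strictly ranks all agents of the other sex. A perfect matching between the sexes is \emph{blocked} by a man and a woman who prefer each other to their assigned partners, and it is \emph{stable} if no pair blocks it. Every instance has a stable matching~\cite{GS}, and some have exponentially many. Knuth~\cite{Knuth} asked for the maximum number, which we write as $f(n)$.

Karlin, Oveis Gharan and Weber~\cite{KOW} proved that $f(n)$ grows only exponentially, which left the base of the exponent to be determined. The base was known to lie between about $2.28$ and $2.999$. We remove more than half of this interval.

\begin{theorem}\label{thm:main}
For every $n\ge1$, an instance with $n$ men and $n$ women has fewer than $2.6^n$ stable matchings.
\end{theorem}

Stable matchings correspond to downsets of the rotation poset~\cite{IL}. We give this poset a potential, to which each agent contributes a bounded amount that depends on the number of its rotations. We then show that the downsets can always be divided into two or three classes, each described by a poset of sufficiently smaller potential. To find the division, we average over the pairs of the man-optimal matching. The numerical part of the proof consists of a nine-row table and an elementary tail estimate.

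In the stable roommates problem, each of $n$ agents strictly ranks all the others, and any two agents may be matched or may block. The best bound previously stated for this problem is also $2.999^n$~\cite{KWY}. Here the exponent can be halved as well.

\begin{theorem}\label{thm:room}
A stable roommates instance with $n$ agents has at most $\sqrt{f(n)}<1.613^n$ stable matchings.
\end{theorem}

\subsection{Related Work}

\paragraph{Lower bounds:}
When $n$ is a power of two, a construction of Irving and Leather~\cite{IL}, analyzed by Knuth (see~\cite{GI}), has $\Omega(2.28^n)$ stable matchings. Thurber~\cite{Thurber} extended it to all $n$ at the cost of a polynomial factor.

\paragraph{Upper bounds:}
The bound in~\cite{KOW} is $2^{17n}$ for large $n$. Palmer and P\'alv\"olgyi~\cite{PP} introduced an entropy argument that reveals partners in random order, and stated the bound $3.55^n+O(1)$. Kawarabayashi, Wada and Yoneda~\cite{KWY} report that the last numerical step of that paper gives a base of about $4.01$. They refine the entropy argument to obtain $2.999^n$.

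\paragraph{Techniques:}
Our proof does not use entropy, but it borrows several ideas. Assigning a chain to each agent, and dividing the downsets according to whether they contain a chosen element, both come from~\cite{KOW}. Analyzing such a recursion with a weighted size is the measure-and-conquer method~\cite{FGK}. Supports and the bound~\eqref{eq:basic} appear in~\cite{KWY}. So does the correspondence between the two kinds of agents in a support of size three, which we derive from Claim~\ref{cl:three}. The ingredients that we believe to be new are the potential, the averaging over first rotations, and Lemma~\ref{lem:sep}, which constrains supports of every size. Theorem~\ref{thm:room} combines the bipartite doubling of Dean and Munshi~\cite{DM} with an adaptation of Zhao's swapping argument for independent sets~\cite{Zhao}.

\paragraph{Counting:}
Counting the stable matchings of a given instance is $\#P$-complete~\cite{IL}. Gusfield~\cite{Gus} lists all $N$ of them in time $O(n^2+nN)$, which is $O(n\,2.6^n)$ by Theorem~\ref{thm:main}.

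\section{Preliminaries and main technical theorem}\label{sec:prelim}

This section isolates the properties of the rotation poset that we need and defines the potential.

All posets are finite. A \emph{chain} is a totally ordered subset. A \emph{downset} is a subset $D$, possibly empty, such that $\rho\prec\sigma\in D$ implies $\rho\in D$. We write $Z(P)$ for the number of downsets of $P$, and we put $\dn\sigma=\{\rho:\rho\preceq\sigma\}$ and $\up\sigma=\{\rho:\rho\succeq\sigma\}$.

\begin{definition}[Matching poset]\label{def:mp}
A \emph{matching poset} on $n$ men and $n$ women is a poset $P$ in which each agent $v$ has a possibly empty chain
$C_v=\{\rho_1(v)\prec\dots\prec\rho_{L_v}(v)\}$
and a list $p_0(v),\dots,p_{L_v}(v)$ of distinct agents of the other sex, such that
\begin{enumerate}
\item[i)] the chains cover $P$, and
\item[ii)] for every downset $D$, giving each $v$ the partner $p_{|D\cap C_v|}(v)$ defines a perfect matching $M_D$.
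\end{enumerate}
An element \emph{involves} $v$ if it belongs to $C_v$.
\end{definition}

\begin{definition}[Potential]
Define a decreasing sequence of weights by
\[
\begin{array}{c|cccccccc|c}
k&1&2&3&4&5&6&7&8&k\ge9\\\hline
\delta_k&\frac{\ln2}{2}&0.1560&0.0993&0.0648&0.0447&0.0326&0.0250&0.0197&\frac{3}{2k(k+1)}
\end{array}
\]
where the decimals are exact. The \emph{potential} of a matching poset is
\[
\Phi(P)=\frac12\sum_v\sum_{k=1}^{L_v}\delta_k .
\]
\end{definition}

Our main technical theorem bounds the number of downsets in terms of the potential.

\begin{theorem}\label{thm:tech}
Every matching poset satisfies $Z(P)\le e^{\Phi(P)}$.
\end{theorem}

It applies to stable matchings through the following restatement of known results.

\begin{theorem}\label{thm:red}
For every instance with $n$ men and $n$ women, there is a matching poset on the same agents whose downsets are in bijection with the stable matchings.
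\end{theorem}

These two theorems imply Theorem~\ref{thm:main}, because $\Phi(P)\le n\sum_k\delta_k$ and
\[
\sum_{k\ge1}\delta_k=\frac{\ln2}{2}+0.4421+\frac16<0.9554<\ln 2.6 .
\]
We prove Theorem~\ref{thm:tech} in Section~\ref{sec:proof} and Theorem~\ref{thm:red} in Section~\ref{sec:rot}.

\section{Proof of main technical theorem}\label{sec:proof}

Let $\sigma$ be an element of a matching poset $P$. The downsets that avoid $\sigma$ are the downsets of $P\setminus\up\sigma$. Those that contain $\sigma$ are the sets $D\cup\dn\sigma$, where $D$ is a downset of $P\setminus\dn\sigma$. Hence
\begin{equation}\label{eq:split}
Z(P)=Z(P\setminus\up\sigma)+Z(P\setminus\dn\sigma).
\end{equation}
Both smaller posets are matching posets. In the first, each chain and its list lose final segments of equal length. In the second, they lose initial segments of equal length.

A \emph{split} of $P$ is a sequence of matching posets $P_1,\dots,P_r$, each with fewer elements than $P$, such that $Z(P)=\sum_iZ(P_i)$. It is \emph{good} if $\sum_ie^{\Phi(P_i)}\le e^{\Phi(P)}$.

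\begin{lemma}\label{lem:main}
Every nonempty matching poset has a good split.
\end{lemma}

Theorem~\ref{thm:tech} follows by induction on $|P|$. The empty poset has $Z=1$ and $\Phi=0$. For any other $P$, a good split gives
$Z(P)=\sum_iZ(P_i)\le\sum_ie^{\Phi(P_i)}\le e^{\Phi(P)}$.

We develop the structure needed for Lemma~\ref{lem:main} in Section~\ref{sec:supp} and prove the lemma in Section~\ref{sec:lemma}. The numerical inequalities used there are checked in Section~\ref{sec:num}.

\subsection{Supports}\label{sec:supp}

Fix a matching poset $P$. Passing from $\dn\sigma\setminus\{\sigma\}$ to $\dn\sigma$ changes the partners of exactly the agents that $\sigma$ involves. These agents are therefore matched among themselves in both matchings, and they form at least two pairs.

\begin{claim}\label{cl:sync}
Suppose that $v$ and $w$ are partners in $M_D$. Then $C_v\setminus D$ and $C_w\setminus D$ are both empty or have the same least element. Likewise, $C_v\cap D$ and $C_w\cap D$ are both empty or have the same greatest element.
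\end{claim}

\begin{proof}
Let $\sigma=\min(C_v\setminus D)$. Replacing $D$ by $D\cup\dn\sigma$ changes the partner of $v$, and hence that of $w$. So $C_w\setminus D$ has an element $\preceq\sigma$, and the first statement follows by symmetry. For the second, take $\sigma=\max(C_v\cap D)$ and replace $D$ by $D\setminus\up\sigma$.
\end{proof}

In particular, if $w=p_i(v)$ with $i\ge1$, then taking $D=\dn\rho_i(v)$ shows that $v=p_j(w)$ for some $j\ge1$ with $\rho_j(w)=\rho_i(v)$.

Call the pairs of $M_\emptyset$ \emph{initial pairs}, and let $[v]$ be the initial pair containing $v$. An initial pair whose chains are empty belongs to every $M_D$ and contributes nothing to $\Phi$, so we discard its agents. By Claim~\ref{cl:sync}, the two chains of any other initial pair $x$ have a common \emph{first element} $\sigma_x$. The \emph{support} of $\tau\in P$ is
\[
U(\tau)=\{x:\sigma_x\preceq\tau\}.
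\]
Elements of $\dn\tau$ involve only agents of the pairs in $U(\tau)$.

For $1\le k\le L_v$, put $U_k(v)=U(\rho_k(v))$ and $u_k(v)=|U_k(v)|$. The sets $U_k(v)$ increase with $k$, and $U_k(v)$ contains the distinct pairs $[p_0(v)],\dots,[p_k(v)]$. Thus
\begin{equation}\label{eq:basic}
u_k(v)\ge k+1 .
\end{equation}
For $1\le i\le L_v$, let $a_i(v)$ be the number of indices $k$ with $[p_i(v)]\notin U_k(v)$. These indices are $1,\dots,a_i(v)$, and $a_i(v)<i$. In words, $v$ can change partners $a_i(v)$ times before its $i$th new partner has to move at all. The next lemma says that two partners cannot both move far in this way unless they meet in an element of large support.

\begin{lemma}[Separation]\label{lem:sep}
Let $w=p_i(m)$ and $m=p_j(w)$ with $i,j\ge1$, and let $\tau=\rho_i(m)=\rho_j(w)$. Then
\[
a_i(m)+a_j(w)+2\le|U(\tau)| .
\]
\end{lemma}

\begin{proof}
Take $m$ to be the man, and write $a=a_i(m)$ and $b=a_j(w)$. Let $A=\dn\rho_a(m)$, with $A=\emptyset$ if $a=0$. By the definition of $a$, the set $A$ is disjoint from $C_w$. We show that $M_A$ matches none of the women $p_0(m),\dots,p_a(m)$ to any of the men $p_0(w),\dots,p_b(w)$.

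Suppose that it matches $w'=p_s(m)$ to $m'=p_t(w)$, where $s\le a<i$ and $t\le b<j$. Then $w'\ne w$ and $m'\ne m$. Since $M_A$ matches $m$ to $p_a(m)$ and $w$ to $p_0(w)$, we have $s<a$ and $t\ge1$.

By Claim~\ref{cl:sync}, the element $\rho_{s+1}(m)\in A$ involves $w'$. So $\pi=\max(C_{w'}\cap A)$ exists and satisfies $\pi\succeq\sigma_{[m]}$. By the same claim, $\pi\in C_{m'}$. The chain $C_{m'}$ also contains $\rho_t(w)$, which lies outside the downset $A$. Hence $\sigma_{[m]}\preceq\pi\prec\rho_t(w)$. This says that $[m]\in U_t(w)$, contradicting $t\le b$.

The $a+b+2$ agents above therefore lie in distinct pairs of $M_A$. All of them have their initial pairs in $U(\tau)$. Since $A\subseteq\dn\tau$, the matching $M_A$ contains every initial pair outside $U(\tau)$, so it arranges the agents of $U(\tau)$ in exactly $|U(\tau)|$ pairs.
\end{proof}

Small supports need separate attention. Call an initial pair \emph{solitary} if no other initial pair has the same first element. A minimal element $\rho$ of $P$ is the first element of every pair in $U(\rho)$, and $|U(\rho)|\ge2$. So if $x$ is solitary, then $\sigma_x$ is not minimal and $|U(\sigma_x)|\ge3$.

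\begin{claim}\label{cl:three}
Let $\rho$ be minimal with $U(\rho)=\{y,z\}$, and let $\tau\succ\rho$ have a support $\{x,y,z\}$ of size three. Then $\dn\tau=\{\rho,\tau\}$, $\tau=\sigma_x$, and $x$ is solitary. Moreover, $\tau$ involves exactly the two agents of $x$ and two of the four agents involved in $\rho$.
\end{claim}

\begin{proof}
Write $y=(m_1,w_1)$, $z=(m_2,w_2)$ and $x=(m_3,w_3)$. Add the elements of $\dn\tau$ one at a time, in an order consistent with $\prec$ that starts with $\rho$. Each step gives at least two of the three men a partner among $w_1,w_2,w_3$ whom they have not had before.

After the first step, the only such partner for $m_1$ or $m_2$ is $w_3$. So the second step moves $m_3$ and exactly one of them, say $m_1$, and produces $(m_1,w_3),(m_2,w_1),(m_3,w_2)$. Now $m_1$ cannot move again, so he keeps $w_3$, and then $m_2$ cannot move either. Hence there is no third step, and all the assertions follow.
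\end{proof}

If $x$ is solitary and $|U(\sigma_x)|=3$, the claim applies with $\tau=\sigma_x$ and any minimal $\rho\prec\sigma_x$. We call the two agents involved in both $\rho$ and $\sigma_x$ the \emph{sponsors} of $x$. We will use two further consequences.

\begin{enumerate}
\item[(a)] An agent $v$ of such a pair $x$ has $L_v=1$ or $u_2(v)\ge4$. Otherwise the claim, applied to $\tau=\rho_2(v)$, would give $\rho_2(v)=\sigma_x$.
\item[(b)] An agent $v$ is a sponsor if and only if $(u_1(v),u_2(v))=(2,3)$, and it then sponsors just one pair. Sponsors clearly have these values. Conversely, if $u_1(v)=2$, then a minimal $\rho\preceq\rho_1(v)$ has $U(\rho)=U_1(v)\ni[v]$, so $\rho=\rho_1(v)$. If also $u_2(v)=3$, apply the claim to $\tau=\rho_2(v)$.
\end{enumerate}

\subsection{Proof of main technical lemma}\label{sec:lemma}

Suppose that $P$ is nonempty and has no good split. Put
\[
\Delta(\sigma)=\Phi(P)-\Phi(P\setminus\up\sigma),\qquad
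g(\sigma)=\Phi(P)-\Phi(P\setminus\dn\sigma).
\]
We will bound the sum of $\Delta(\sigma_x)$ over the initial pairs from above by assigning a cost to each agent, and from below by assigning a credit to each agent. Every credit will turn out to cover the corresponding cost, which gives a contradiction.

\paragraph{Costs:}
For $t>0$, define
\[
\ell(t)=-\ln(1-e^{-t}),\qquad h(t)=\ln\bigl(1+\sqrt{1-e^{-2t}}\bigr),
\]
and set $\lambda_L=\ell(2\delta_L)$ and $\eta=0.018$. The function $\ell$ is convex and decreasing. For $s,t>0$ we have
\begin{equation}\label{eq:h}
\ell(s+t)\le\ell(2s)+\ln2-h(t).
\end{equation}
Indeed, with $z=e^{-s}$, $q=e^{-t}$ and $r=\sqrt{1-q^2}$, this inequality reads $(1+r)z^2-2qz+(1-r)\ge0$, and the left side is a perfect square.

The \emph{cost} of an agent $v$ with $L=L_v$ is
\[
c(v)=\begin{cases}
\ell(\delta_L)&\text{if $[v]$ is solitary and $u_1(v)\ge4$,}\\
\lambda_L+\delta_1-\eta&\text{if $[v]$ is solitary and $u_1(v)=3$,}\\
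\lambda_L+\delta_L-h(\delta_{L-1})+\eta&\text{if $v$ is a sponsor,}\\
\lambda_L&\text{otherwise.}
\end{cases}
\]
The cases are disjoint, since the initial pair of a sponsor is not solitary.

\begin{claim}\label{cl:cost}
$\sum_x\Delta(\sigma_x)<\frac12\sum_vc(v)$.
\end{claim}

\begin{proof}
The split~\eqref{eq:split} is not good, so $e^{-\Delta(\sigma)}+e^{-g(\sigma)}>1$. Equivalently,
\begin{equation}\label{eq:two}
\Delta(\sigma)<\ell(g(\sigma))\qquad\text{for every }\sigma\in P .
\end{equation}
Note also that every agent $v$ involved in $\sigma$ contributes at least $\delta_{L_v}/2$ to $g(\sigma)$.

First consider a solitary pair $x$ with $|U(\sigma_x)|=3$. Write $\sigma=\sigma_x$ and $\dn\sigma=\{\rho,\sigma\}$, and let $S$ be the set of the two sponsors of $x$. Put
\[
\varepsilon=\frac12\sum_{s\in S}\delta_{L_s},\qquad \kappa=e^{\delta_1+g(\rho)-\varepsilon}.
\]
Here $g(\rho)-\varepsilon$ is the contribution to $g(\rho)$ of the other two agents of $\rho$, so $1<\kappa\le e^{2\delta_1}=2$.

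Two applications of~\eqref{eq:split} split $P$ into
\[
P\setminus\up\rho,\qquad P\setminus(\{\rho\}\cup\up\sigma),\qquad P\setminus\dn\sigma .
\]
In $P\setminus\up\sigma$ the sponsors have chains of length one, and no chain is longer than it is in $P$. Deleting $\rho$ from that poset therefore lowers the potential by at least $\ln\kappa$. Set
\[
y=e^{-\Delta(\rho)},\qquad y'=e^{-\Delta(\sigma)},\qquad r=1-e^{-g(\rho)},\qquad r'=1-e^{-g(\sigma)} .
\]
Since this split is not good, $y+y'/\kappa>r'$. By~\eqref{eq:two}, we also have $y>r$ and $y'>r'$.

The function $F(t)=t\max\{r',\kappa(r'-t)\}$ is nondecreasing for $t\ge0$, because the second term attains the maximum only when $t\le(1-1/\kappa)r'\le r'/2$. Hence
\[
yy'>F(y)\ge F(r)\ge\kappa r(r'-r).
\]
We have $r'-r=e^{-g(\rho)}(1-e^{-g'})$, where
\[
g'=g(\sigma)-g(\rho)=\frac12\sum_{v\in x}\delta_{L_v}+\frac12\sum_{s\in S}\delta_{L_s-1}.
\]
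Taking logarithms gives $\Delta(\rho)+\Delta(\sigma)<\ell(g(\rho))+\ell(g')-\delta_1+\varepsilon$. Now assign a different sponsor to each agent of $x$, and bound $\ell(g')$ by convexity and~\eqref{eq:h}. Since $\ln2=2\delta_1$, we obtain
\begin{equation}\label{eq:three}
\Delta(\rho)+\Delta(\sigma)<\ell(g(\rho))+\frac12\sum_{v\in x}c(v)+\frac12\sum_{s\in S}\bigl(c(s)-\lambda_{L_s}\bigr).
\end{equation}

The term $\Delta(\rho)$ occurs twice in $\sum_x\Delta(\sigma_x)$. By (b), the four agents of $\rho$ sponsor at most two pairs in total. We can therefore apply~\eqref{eq:three} to every solitary pair with $|U(\sigma_x)|=3$, using a different term of the sum for $\Delta(\rho)$ each time. Apply~\eqref{eq:two} to all the remaining terms. It is then left to bound $\ell(g(\sigma_x))$ for the other solitary pairs and for all nonsolitary pairs.

If $x$ is solitary and $|U(\sigma_x)|\ge4$, convexity gives
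$\ell(g(\sigma_x))\le\frac12\sum_{v\in x}\ell(\delta_{L_v})$.
If $\sigma$ is the first element of exactly $q\ge2$ pairs, then $g(\sigma)$ is at least the average of $2\delta_{L_v}$ over their $2q$ agents. So $q\,\ell(g(\sigma))\le\frac12\sum\lambda_{L_v}$, where the sum is over those agents. Adding these bounds proves the claim.
\end{proof}

\paragraph{Credits:}
Let $\gamma=3/64$, and define
\[
\psi(t)=\begin{cases}\gamma t&\text{if }0\le t\le3,\\[2pt]
\frac{21}{64}-\frac{3}{4(t+1)}&\text{if }t\ge3,\end{cases}
\qquad\qquad \chi(u)=\psi(u/2-1).
\]
Both functions are increasing, concave and differentiable. We have $\chi'\le\gamma/2$ and $\chi(5)=3\gamma/2$, and $\chi(u)=\frac{21}{64}-\frac3{2u}$ for $u\ge8$. The \emph{credit} of $v$ is
\[
V(v)=\sum_{k=1}^{L_v}\delta_ku_k(v)+\sum_{k:\,u_k(v)\ge5}\bigl(\psi(a_k(v))-\chi(u_k(v))\bigr).
\]
The second sum moves credit between partners. Lemma~\ref{lem:sep} guarantees that it creates none.

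\begin{claim}\label{cl:credit}
$\sum_x\Delta(\sigma_x)\ge\frac12\sum_vV(v)$.
\end{claim}

\begin{proof}
Since $\Delta(\sigma)=\frac12\sum_v\sum_{k:\,\sigma\preceq\rho_k(v)}\delta_k$, we have
\[
\sum_x\Delta(\sigma_x)=\frac12\sum_v\sum_k\delta_ku_k(v).
\]
The remaining terms of $\sum_vV(v)$ come in pairs, indexed by $(m,i)$ and $(w,j)$ as in Lemma~\ref{lem:sep}, with a common support size $u$. By concavity and that lemma,
\[
\psi(a_i(m))+\psi(a_j(w))\le2\psi\Bigl(\frac{a_i(m)+a_j(w)}2\Bigr)\le2\chi(u).
\]
So each pair of terms has a nonpositive sum.
\end{proof}

To bound the credit of a single agent, put $\gamma_k=\psi(k)-\psi(k-1)$ and $\beta_k=\delta_k-\gamma_k$. Thus $\gamma_k=\gamma$ for $k\le3$, and $\gamma_k=\frac3{4k(k+1)}$ for $k\ge4$. The values of the weights give $\beta_k>\gamma/2$ for $k\le4$, and $0<\beta_k<\gamma/2$ for $k\ge5$. Define
\begin{gather*}
T_1=2\beta_1,\qquad T_2=4\beta_2-\gamma,\qquad T_3=4\beta_3-\gamma,\qquad T_4=5\beta_4-\tfrac32\gamma,\\
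T_k=\sqrt{6\beta_k}-\tfrac{21}{64}\quad(k\ge5).
\end{gather*}
Let $B(1)=2\delta_1$, $B(2)=2\delta_1+4\delta_2$, $B(3)=2\delta_1+4\delta_2+4\delta_3$, and
\begin{equation}\label{eq:B}
B(L)=(L+1)\bigl(\psi(L-1)+\delta_L\bigr)-\chi(L+1)+\sum_{k<L}T_k\qquad(L\ge4).
\end{equation}
In the next claim the agent $v$ is fixed, and we omit it from the notation.

\begin{claim}\label{cl:agent}
$V\ge B(L)+E$, where
\[
E=\begin{cases}
2\delta_1-\eta&\text{if }u_1\ge4,\\
\delta_1-\eta&\text{if $u_1=3$, and $L=1$ or $u_2\ge4$,}\\
-\delta_2&\text{if }(u_1,u_2)=(2,3),\\
0&\text{otherwise.}
\end{cases}
\]
\end{claim}

\begin{proof}
For $k\le3$ and $u\ge5$ we have $\delta_ku-\chi(u)\ge5\delta_k-\frac32\gamma\ge4\delta_k$. So if $L\le3$, then $V\ge\sum_k\delta_k\min\{u_k,4\}$, and the claim follows from~\eqref{eq:basic}.

Assume that $L\ge4$. At least $L+1-u_k$ of the distinct pairs $[p_0],\dots,[p_L]$ lie outside $U_k$, and $[p_0]$ is not among them. Therefore
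\[
\sum_{i=1}^L\psi(a_i)=\sum_{k<L}\gamma_k\,|\{i:a_i\ge k\}|\ge(L+1)\psi(L-1)-\sum_{k<L}\gamma_ku_k .
\]
Let $z_k=\psi(a_k)$ if $u_k\le4$, and let $z_k=\chi(u_k)$ otherwise. Then $V=\sum_k(\delta_ku_k+\psi(a_k)-z_k)$, so
\begin{equation}\label{eq:V}
V\ge(L+1)\psi(L-1)+\sum_{k<L}(\beta_ku_k-z_k)+(\delta_Lu_L-z_L).
\end{equation}

For $k\ge4$ we have $u_k\ge5$, and hence $z_k=\chi(u_k)$. The convex function $\delta_Lu-\chi(u)$ is nondecreasing for $u\ge L+1$, because
\[
\chi'(L+1)=\min\Bigl\{\frac3{128},\frac3{2(L+1)^2}\Bigr\}\le\delta_L .
\]
So the last term of~\eqref{eq:V} is at least $(L+1)\delta_L-\chi(L+1)$. The function $\beta_4u-\chi(u)$ is increasing, so it is at least $T_4$ for $u\ge5$. For $k\ge5$, the convex function $\beta_ku-\chi(u)$ takes its minimum value $T_k$ at $u=\sqrt{3/(2\beta_k)}\ge8$.

It remains to show that $e_1+e_2+e_3\ge E$, where $e_k=\beta_ku_k-z_k-T_k$. If $k\le3$ and $u_k\ge5$, then $\beta_ku_k-z_k\ge5\beta_k-\frac32\gamma$. For $k=1,2,3$ respectively, this gives
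\[
e_1\ge2\beta_1,\qquad e_2\ge\beta_2-\gamma/2\ge\gamma,\qquad e_3\ge\beta_3-\gamma/2\ge\gamma-\eta>0 .
\]
If instead $u_k\le4$, then
\[
e_1=(u_1-2)\beta_1,\qquad e_k=(u_k-4)\beta_k+\gamma(1-a_k)\quad(k=2,3).
\]
Recall that $a_k<k$. More generally, $u_j=u_k$ forces $U_j=U_k$ and hence $a_k<j$. There are three cases.

\begin{itemize}
\item Suppose that $u_1\ge4$. Then $a_k=0$ whenever $u_k=4$. So $e_1+e_2+e_3\ge2\beta_1+\gamma+(\gamma-\eta)=2\delta_1-\eta$.

\item Suppose that $u_1\le3$ and $u_2\ge4$. Then $a_k\le1$ whenever $u_k=4$, so $e_2,e_3\ge0$. This suffices if $u_1=2$. If $u_1=3$, then $e_1=\delta_1-\gamma$, and we need $e_2+e_3\ge\gamma-\eta$. That holds if $u_3\ge5$. If $u_3=4$, then $U_3=\{[p_0],\dots,[p_3]\}$, so $U_1$ contains $[p_2]$ or $[p_3]$. Hence $a_2=0$ or $a_3=0$, and $e_2+e_3\ge\gamma$.

\item Suppose that $u_2=3$. Then $e_2+e_3\ge-\beta_2-\gamma=-\delta_2$. Also, $e_1=0$ if $u_1=2$, and $e_1=\beta_1>\delta_2$ if $u_1=3$.\qedhere
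\end{itemize}
\end{proof}

The weights were chosen to satisfy the following inequalities, which do not depend on the poset.

\begin{claim}\label{cl:num}
Let $\mu_L=\ell(\delta_L)-\ln2+\eta$ and $s_L=\delta_2+\eta+\delta_L-h(\delta_{L-1})$. Then $B(L)\ge\lambda_L$ and $B(L)\ge\mu_L$ for all $L\ge1$, and $B(L)\ge\lambda_L+s_L$ for all $L\ge2$.
\end{claim}

Claims~\ref{cl:agent} and~\ref{cl:num} give $V(v)\ge c(v)$ in each of the four cases defining $c(v)$. In the first case, use $B(L)\ge\mu_L$. In the second, use (a) and $B(L)\ge\lambda_L$. For a sponsor, use $B(L)\ge\lambda_L+s_L$. Every other agent has $E\ge0$ by (b), so $B(L)\ge\lambda_L$ suffices. Claims~\ref{cl:cost} and~\ref{cl:credit} now yield
\[
\sum_x\Delta(\sigma_x)<\frac12\sum_vc(v)\le\frac12\sum_vV(v)\le\sum_x\Delta(\sigma_x).
\]
This contradiction proves Lemma~\ref{lem:main}.\qed

\subsection{Proof of the numerical claim}\label{sec:num}

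For $L\le9$, Claim~\ref{cl:num} can be read from the table below. Each entry comes from substituting into the definitions. The values of $T_L$ and $B(L)$ are rounded down, and the others are rounded up.
\[
\begin{array}{c|r|c|c|c|r}
L&\multicolumn{1}{c|}{T_L}&B(L)&\lambda_L&\mu_L&\multicolumn{1}{c}{s_L}\\\hline
1&0.59939&\ln2&\ln2&0.5529&\\
2&0.38962&1.3171&1.3167&1.2598&-0.204\\
3&0.16282&1.7143&1.7142&1.6838&-0.143\\
4&0.06618&2.1086&2.1075&2.0936&-0.114\\
5&0.01567&2.4612&2.4591&2.4550&-0.080\\
6&-0.03071&2.7665&2.7628&2.7646&-0.049\\
7&-0.06423&3.0302&3.0207&3.0263&-0.025\\
8&-0.09212&3.2639&3.2537&3.2619&-0.005\\
9&&3.4831&3.4179&3.4276&0.012
\end{array}
\]

Now let $L\ge10$. For $k\ge9$ we have $\beta_k=\frac3{4k(k+1)}$, so~\eqref{eq:B} becomes
\[
B(L)=\frac{141}{64}+\sum_{k\le8}T_k+\frac3{4L}+\frac3{2(L+1)}+\frac3{\sqrt2}\sum_{k=9}^{L-1}\frac1{\sqrt{k(k+1)}} .
\]
The first two terms add up to more than $3.2497$. The last sum is at least $\ln(L/9)$, since $1/\sqrt{k(k+1)}\ge\ln(1+1/k)$. On the other side, the inequalities $\ell(t)\le t/2-\ln t$ and $\ln(1+\frac1L)\le\frac1{2L}+\frac1{2(L+1)}$ give
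\[
\lambda_L\le\ln\frac{L(L+1)}3+\delta_L\le2\ln\frac L9+\ln27+\frac2L-\frac1{L+1}.
\]
Put $\theta=0.1213<3/\sqrt2-2$. As $\ln27<3.2959$ and $\frac5{2(L+1)}-\frac5{4L}\ge\frac1L$, we get
\[
B(L)-\lambda_L\ge-0.0462+\theta\ln\frac L9+\frac1L .
\]
For $b>0$, the minimum of $\theta\ln(L/9)+b/L$ over real $L>0$ is $\theta\bigl(1+\ln\frac b{9\theta}\bigr)$. This exceeds $0.110$ for $b=1$, and it exceeds $0.221$ for $b=5/2$. Hence
\begin{equation}\label{eq:tail}
B(L)-\lambda_L>\eta\qquad\text{and}\qquad B(L)-\lambda_L>0.174-\frac3{2L}.
\end{equation}
The first inequality gives both $B(L)\ge\lambda_L$ and $B(L)\ge\mu_L$, because $\ell(t)\le\ell(2t)+\ln2$.

Finally, $1-e^{-t}\ge t/(1+t)$ implies
\[
1-e^{-2\delta_{L-1}}\ge\frac3{L^2-L+3}\ge\frac3{(L-1/3)^2}.
\]
Together with $\ln(1+t)\ge2t/(2+t)$, this gives $h(\delta_{L-1})\ge\sqrt3/(L+0.54)\ge1.64/L$. Since $\delta_L\le0.14/L$ and $\delta_2+\eta=0.174$, we have $s_L\le0.174-\frac3{2L}$. The second inequality in~\eqref{eq:tail} completes the proof.\qed

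\section{Rotations and the rotation poset}\label{sec:rot}

We now derive Theorem~\ref{thm:red} from the standard theory of rotations.

\begin{definition}[Rotation]
Let $M$ be a stable matching. A cyclic sequence $(m_0,w_0),\dots,(m_{k-1},w_{k-1})$ of $k\ge2$ pairs of $M$ is a \emph{rotation exposed in $M$} if, for each $i$ modulo $k$, the first woman after $w_i$ on the list of $m_i$ who prefers $m_i$ to her partner in $M$ is $w_{i+1}$. To \emph{eliminate} the rotation is to rematch each $m_i$ to $w_{i+1}$.
\end{definition}

Eliminating a rotation gives its men strictly worse partners and its women strictly better ones. It changes no other pair. We use two published results.

\begin{theorem}[{\cite[Theorem 4.1]{IL}; see also \cite[Section 2.5]{GI}}]\label{thm:IL}
The rotations of an instance carry a partial order with the following properties. Starting from the man-optimal stable matching, the rotations of any downset $D$ can be eliminated in any order consistent with the partial order. The result is a stable matching $M_D$ that depends only on $D$. The map $D\mapsto M_D$ is a bijection from the downsets to the stable matchings.
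\end{theorem}

\begin{lemma}[{\cite[Claim 4.6]{KOW}}]\label{lem:chain}
In this order, the rotations containing any given agent form a chain.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $P$ be the poset of Theorem~\ref{thm:IL}, and let $C_v$ be the chain that Lemma~\ref{lem:chain} gives for $v$. These chains cover $P$. Let $p_0(v)$ be the partner of $v$ in the man-optimal matching, and let $p_k(v)$ be the partner that $v$ receives when $\rho_k(v)$ is eliminated.

A downset $D$ meets $C_v$ in an initial segment, whose rotations are eliminated in order. So the partner of $v$ in $M_D$ is $p_{|D\cap C_v|}(v)$. The sequence $p_0(v),p_1(v),\dots$ is strictly monotone in the preferences of $v$, so its members are distinct. Thus $P$ satisfies Definition~\ref{def:mp}.
\end{proof}

\section{Stable roommates}

\begin{proof}[Proof of Theorem~\ref{thm:room}]
Number the agents $1,\dots,n$. Create a man $i^+$ and a woman $i^-$ for each agent $i$. Each of them ranks the opposite-sex copies of the other agents as $i$ does, and ranks the other copy of $i$ last. It suffices to map ordered pairs $(A,B)$ of stable roommate matchings injectively to stable matchings of this bipartite instance.

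Let $\hi(i)$ and $\lo(i)$ be the better and the worse of $A(i)$ and $B(i)$ for agent $i$, and let $S=\{i:A(i)\ne B(i)\}$. Give $i\in S$ \emph{type} $A$ or $B$ according to which matching it prefers. Suppose that $i$ has type $A$, and let $j=A(i)$. Then $j\in S$, and $j$ prefers $B(j)$ to $i$ because $B$ is stable. The same holds with $A$ and $B$ exchanged. So $\hi$ and $\lo$ are mutually inverse permutations of $S$ that reverse types.

Call two distinct agents $i$ and $j$ \emph{linked} if $i$ strictly prefers $j$ to $\lo(i)$ and $j$ strictly prefers $i$ to $\lo(j)$. Linked agents belong to $S$ and have different types, since otherwise they would block $A$ or $B$. Let $G$ be the graph on $S$ whose edges are the linked pairs and the pairs $\{i,\hi(i)\}$. Every edge of $G$ joins different types, and $G$ is determined by the unordered sets $\{A(i),B(i)\}$.

Define a perfect matching $N$ as follows. For $i\notin S$, match $i^+$ to $A(i)^-$. In a component of $G$ whose least agent has type $A$, match each $i^+$ to $\hi(i)^-$, so that each $i^-$ receives $\lo(i)^+$. In the other components, exchange the roles of $\hi$ and $\lo$.

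Suppose that $(i^+,j^-)$ blocks $N$. Then $i\ne j$, and $i$ and $j$ are linked, so they lie in one component. Consequently either $i^+$ is matched to $\hi(i)^-$ or $j^-$ is matched to $\hi(j)^+$. So one of $i$ and $j$ prefers the other to both of its roommates, while the other prefers it to at least one roommate. They block $A$ or $B$, which is impossible. Hence $N$ is stable.

The partners of $i^+$ and $i^-$ in $N$ reveal $\{A(i),B(i)\}$, so $N$ determines $G$. It also reveals the type of the least agent in each component. Types alternate along edges, so $N$ determines all the types, and with them $(A,B)$.
\end{proof}

\section{Conclusion}

The exponential growth rate of $f(n)$ lies between about $2.28$ and $2.6$, and its exact value remains open. The corresponding question for roommates is equivalent to it. Appending the agents of the same sex to every list turns a bipartite instance into a roommates instance and keeps its stable matchings stable. So for even $n$, the maximum for $n$ roommates lies between $f(n/2)$ and $\sqrt{f(n)}$.

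Our proof splits only at first rotations, and its potential records only the lengths of the chains. Relaxing either restriction is a natural way to try to move closer to the Irving--Leather construction.

\begin{thebibliography}{KOW18}

\bibitem[DM10]{DM} B.~C. Dean and S.~Munshi. Faster algorithms for stable allocation problems. \emph{Algorithmica}, 58:59--81, 2010.

\bibitem[FGK09]{FGK} F.~V. Fomin, F.~Grandoni, and D.~Kratsch. A measure \& conquer approach for the analysis of exact algorithms. \emph{J. ACM}, 56(5), 2009.

\bibitem[GI89]{GI} D.~Gusfield and R.~W. Irving. \emph{The Stable Marriage Problem: Structure and Algorithms}. MIT Press, 1989.

\bibitem[GS62]{GS} D.~Gale and L.~S. Shapley. College admissions and the stability of marriage. \emph{Amer. Math. Monthly}, 69:9--15, 1962.

\bibitem[Gus87]{Gus} D.~Gusfield. Three fast algorithms for four problems in stable marriage. \emph{SIAM J. Comput.}, 16:111--128, 1987.

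\bibitem[IL86]{IL} R.~W. Irving and P.~Leather. The complexity of counting stable marriages. \emph{SIAM J. Comput.}, 15:655--667, 1986.

\bibitem[Knu76]{Knuth} D.~E. Knuth. \emph{Mariages stables et leurs relations avec d'autres probl\`emes combinatoires}. Presses de l'Universit\'e de Montr\'eal, 1976.

\bibitem[KOW18]{KOW} A.~R. Karlin, S.~Oveis Gharan, and R.~Weber. A simply exponential upper bound on the maximum number of stable matchings. In \emph{STOC}, 2018. arXiv:1711.01032.

\bibitem[KWY26]{KWY} K.~Kawarabayashi, H.~Wada, and M.~Yoneda. A sub-$3^n$ upper bound on the number of stable matchings. arXiv:2611.06604, 2026.

\bibitem[PP21]{PP} C.~Palmer and D.~P\'alv\"olgyi. At most $3.55^n$ stable matchings. In \emph{FOCS 2021}, pages 217--227. arXiv:2011.00915.

\bibitem[Thu02]{Thurber} E.~G. Thurber. Concerning the maximum number of stable matchings in the stable marriage problem. \emph{Discrete Math.}, 248:195--219, 2002.

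\bibitem[Zha10]{Zhao} Y.~Zhao. The number of independent sets in a regular graph. \emph{Combin. Probab. Comput.}, 19:315--320, 2010.

\end{thebibliography}
\end{document}
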